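\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}

\title{\bf Pointwise two-point function estimates for long-range percolation beyond the line $d=3\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider percolation on $\Z^d$ in which $x$ and $y$ are joined with probability $1-\exp(-\beta\|x-y\|^{-d-\alpha})$. For $d\geq3$, existing non-perturbative determinations of the critical behaviour require $\alpha\leq d/3$, and those of the pointwise two-point function also require $\alpha<2$. We prove that for each $d\geq3$ there is $\eps>0$ such that the critical two-point function has the same order as the Green's function of the associated random walk for all $\alpha<d/3+\eps$, where for $d=6$ we assume $\alpha\leq2$. For $d=3,4,5$ this verifies Sak's prediction on an interval of models \emph{below} their upper critical dimension and, by a conditional theorem of Hutchcroft, gives the non-mean-field exponent $\delta=(d+\alpha)/(d-\alpha)$ there. We also obtain the triangle condition, with no spread-out assumption, for $d\geq7$ and $\alpha<d/3+\eps$ and at the doubly marginal point $d=6$, $\alpha=2$. For $\alpha<d/3$ the results hold for every kernel comparable to $\|x\|^{-d-\alpha}$.
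\end{abstract}

\section{Introduction}

Fix a norm $\|\cdot\|$ on $\R^d$ and $\alpha>0$. Call $J:\Z^d\to[0,\infty)$ an \textbf{admissible kernel} if $J(0)=0$, $J(x)=J(-x)$, and
\[
c_J\|x\|^{-d-\alpha}\leq J(x)\leq C_J\|x\|^{-d-\alpha}\qquad(x\neq0)
\]
for some positive constants $c_J,C_J$. The \textbf{standard kernel} is $J(x)=\|x\|^{-d-\alpha}$. In \textbf{long-range percolation}, each edge $\{x,y\}$ is open independently with probability $1-e^{-\beta J(y-x)}$. We denote the law by $\P_\beta$, the critical point by $\beta_c$, the cluster of the origin by $K$, and the susceptibility by $\chi(\beta)=\E_\beta|K|$.

Mean-field critical behaviour is expected when $d>\min\{6,3\alpha\}$. It follows \cite{AN,BA} from the finiteness at $\beta_c$ of the triangle diagram
\[
\nabla_\beta=\sum_{x,y}\P_\beta(0\lr x)\P_\beta(x\lr y)\P_\beta(y\lr0).
\]
For sufficiently spread-out kernels this was verified by the lace expansion \cite{HHS}. For such kernels, Chen and Sakai \cite{CS1,CS2} showed that if $d>\min\{6,3\alpha\}$ or $(d,\alpha)=(6,2)$ then $\P_{\beta_c}(0\lr x)$ has the order of the random walk Green's function, namely
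\[
G(x)=\begin{cases}\langle x\rangle^{-d+\alpha}&\alpha<2,\\
\langle x\rangle^{-d+2}/\log\langle x\rangle&\alpha=2,\\
\langle x\rangle^{-d+2}&\alpha>2,\end{cases}
\qquad\text{where }\langle x\rangle=\max\{2,\|x\|\}.
\]
The more recent methods of \cite{DP,DMPS} also need a small parameter.

The first proof of the triangle condition without such an assumption is due to Hutchcroft \cite{H24}, and covers admissible kernels with $\alpha<\min\{1,d/3\}$. He later developed a renormalization group method for smooth radial kernels. It gives the mean-field volume tail and scaling limit for all $\alpha<d/3$ \cite{I}, and the logarithmic corrections for $\alpha=d/3<2$ \cite{III}. For $d>6$ and $\alpha\geq d/3$, and for $(d,\alpha)=(6,2)$, the mean-field volume tail of \cite{I} is conditional on two-point estimates that were known only for spread-out models. Our first theorem reaches into these cases.

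\begin{theorem}\label{thm:triangle}
The triangle condition $\nabla_{\beta_c}<\infty$ holds in each of the following cases.
\begin{enumerate}
\item $J$ is admissible and $\alpha<d/3$.
\item $J$ is the standard kernel, $d=6$ and $\alpha=2$.
\item $J$ is the standard kernel, $d\geq7$ and $\alpha<d/3+\eps$, where $\eps=\eps(d,\|\cdot\|)>0$.
\end{enumerate}
Hence in these cases $\P_{\beta_c}(|K|\geq n)\asymp n^{-1/2}$, $\chi(\beta_c-h)\asymp h^{-1}$ and $\P_{\beta_c+h}(|K|=\infty)\asymp h$ as $n\to\infty$ and $h\downarrow0$.
\end{theorem}

Here $\asymp$, $\preceq$ and $\succeq$ denote relations holding up to positive constants. Unless stated otherwise, these may depend on $d$, the norm and $J$.

\medskip\noindent\textbf{Sak's prediction and the critical two-point function.}
Sak's prediction \cite{Sak} is that $\P_{\beta_c}(0\lr x)$ decays like $\|x\|^{-d+\alpha}$ for all $\alpha$ below a crossover value $\alpha_c(d)$, which is close to $2$ when $d\geq2$. The upper bound holds in a spatially averaged sense for all $\alpha<d$ \cite{H22}, and the matching lower bound holds for $\alpha<1$ \cite{BB}. Both were made pointwise for $\alpha<1$ in \cite{H24}. For smooth radial kernels, the pointwise estimate was derived in \cite{II} from a \emph{correlation length condition} (CL), which was verified for $\alpha<1$ and for $\alpha\leq d/3$ with $\alpha<2$ \cite{II,III}. In dimensions $3$, $4$ and $5$, these results include no model below its upper critical dimension.

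\begin{theorem}[The critical two-point function]\label{thm:critical}
For each $d\geq3$ and each norm there is $\eps>0$ with the following property. Suppose that either
\begin{itemize}
\item[\rm(A)] $d\geq1$, $J$ is admissible and $\alpha<d/3$; or
\item[\rm(B)] $d\geq3$, $J$ is the standard kernel and $d/3\leq\alpha<d/3+\eps$, with $\alpha=2$ if $d=6$.
\end{itemize}
Then $\P_{\beta_c}(0\lr x)\asymp G(x)$ for all $x\in\Z^d$.
\end{theorem}

For the standard kernel, the new cases are those with $\alpha>d/3$ or $\alpha\geq2$. The restriction for $d=6$ should be necessary, since a different logarithmic correction is predicted when $\alpha>2$; see \cite{III}.

When $\alpha<2$ our proof also verifies (CL). It is shown in \cite[Section II.1.2]{II} that (CL) and $d<3\alpha$ imply the volume tail below, so that this conclusion becomes unconditional.

\begin{corollary}\label{cor:volume}
If $d\in\{3,4,5\}$, $J$ is the standard kernel and $d/3<\alpha<d/3+\eps$, then
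\[
\P_{\beta_c}(|K|\geq n)\asymp n^{-(d-\alpha)/(d+\alpha)}\qquad\text{for all }n\geq1.
\]
\end{corollary}

\noindent\textbf{The slightly subcritical two-point function.}
As in \cite{H24}, let $\xi(\beta)$ be the infimal $r\geq1$ for which $\sum_{x\in[-r,r]^d}\P_\beta(0\lr x)\geq\chi(\beta)/2$. The near-critical estimate of that paper extends as well.

\begin{theorem}[The slightly subcritical two-point function]\label{thm:subcritical}
Suppose that {\rm(A)} or {\rm(B)} holds and that $\alpha<2$. Then $\chi(\beta)\asymp\xi(\beta)^\alpha$ and
\[
\P_\beta(0\lr x)\asymp\|x\|^{-d+\alpha}\left(1\vee\frac{\|x\|}{\xi(\beta)}\right)^{-2\alpha}
\]
for all $\beta_c/2\leq\beta\leq\beta_c$ and $x\neq0$.
\end{theorem}

\begin{remark}
We do not prove the conjecture of \cite{H24} that $\P_{\beta_c}(0\lr x)\preceq\|x\|^{-d+\alpha}$ for \emph{every} $\alpha$, and we do not reach $\alpha_c(d)$ for $d<6$. Our $\eps$ is not explicit, and nothing here is new for $d\leq2$.
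\end{remark}

\noindent\textbf{About the proof.}
We use the cut-off flow of \cite{I}, in which edges are added in order of scale. The flow is close to that of a branching random walk as long as a certain interaction term $g_r$ is small. The hydrodynamic theorem of \cite{III} implies that $g_r\to0$ when $\alpha=d/3$, so that for slightly larger $\alpha$ it is small at one large scale. The tree-graph inequalities then allow it to grow like $r^{3\alpha-d}$, and the main task is to rule this out.

For $d\leq5$ we show that cycles of clusters make the tree-graph inequality overcount, and that the amount of overcounting is enough to stop the growth. This is a one-sided version of the mechanism behind the $\eps$-expansion; compare \cite{Slade,LSW} for weakly coupled spin systems and the second-order computation of \cite{III} at $d=3\alpha$. For $d\geq7$ we use instead the diffusive spreading of clusters. For $\alpha\geq2$ the pointwise estimates come from a comparison with a random walk, in the spirit of \cite{DP,DMPS}, and a contraction argument of the kind used in \cite{H24}.

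\section{Proof}

We use freely the Harris and BK inequalities, Russo's formula \cite{Grimmett}, the sharpness of the phase transition \cite{AB}, and the tree-graph inequalities \cite{AN}, which give $\E|K|^j\preceq(\E|K|)^{2j-1}$ for each $j$. Rescaling the norm, we assume that $\min\{\|x\|:x\in\Z^d\setminus\{0\}\}=1$. We write $B_r=\{x\in\Z^d:\|x\|\leq r\}$, $|\cdot|$ for the Euclidean norm, and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$.

\subsection{The cut-off flow}

This subsection adapts the framework of \cite{I} to admissible kernels. Let $\beta_*=1/(2\|J\|_1)\leq\beta_c/2$ and take $\beta\in[\beta_*,\beta_c]$. For $1\leq r\leq\infty$ put
\[
J_r(x)=J(x)\bigl(1-(\|x\|/r)^{d+\alpha}\bigr)_+,
\]
so that $J_1=0$ and $J_\infty=J$. For the standard kernel this is the cut-off of \cite{I}. Let $\P_r$, $\tau_r$ and $\chi_r$ be the law, two-point function and susceptibility of the model with kernel $\beta J_r$; we call its clusters \emph{$r$-clusters}. For $r<\infty$ this model has finite range and is subcritical, since $J_r\leq(1-r^{-d-\alpha})J$. We have
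\begin{equation}\label{eq:A}
(J-J_r)(x)\asymp(r\vee\|x\|)^{-d-\alpha}\quad(x\neq0),\qquad A_r:=\beta\|J-J_r\|_1\asymp r^{-\alpha}.
\end{equation}
For $r>1$ write $\beta\partial_rJ_r=a_rD_r$, where $a_r=-\partial_rA_r\asymp r^{-\alpha-1}$. Then $D_r$ is a symmetric probability distribution, of order $r^{-d}$ on $\{0<\|x\|<r\}$ and zero elsewhere. Define
\[
\psi_r=A_r\tau_r,\qquad y_r=A_r\chi_r,\qquad\mu_r=\tau_r/\chi_r.
\]
Since $\tau_r$ is positive definite, $\hat\mu_r\geq0$.

For $s<r\leq\infty$ let $\Delta=\beta(J_r-J_s)$. We can sample $\P_r$ by adding to a sample of $\P_s$ independent \emph{new edges} with probabilities $1-e^{-\Delta}\leq\Delta$. Cutting a simple path at its new edges and applying BK gives
\begin{equation}\label{eq:BK}
\tau_r\leq\tau_s+\tau_s*\Delta*\tau_r,\qquad\tau_r\leq\sum_{n\geq0}(\tau_s*\Delta)^{*n}*\tau_s.
\end{equation}
Summing over $\Z^d$, and using that $\chi(\beta_c)=\infty$, we get
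\begin{equation}\label{eq:lowerchi}
\chi_r\geq\bigl(A_r+1/\chi(\beta)\bigr)^{-1},\qquad\text{so that $y_r\geq1$ when }\beta=\beta_c.
\end{equation}

We use the time $t=-\log A_r=\alpha\log r+O(1)$, write a dot for $d/dt$, and often omit the subscript $r$. Differential inequalities hold almost everywhere and can be integrated. Russo's formula reads
\[
\partial_r\tau_r(x)=a_r\sum_{w,w'}D_r(w'-w)\P_r(0\lr w,\ w'\lr x,\ w\nleftrightarrow w').
\]
The BK and Harris inequalities therefore give
\begin{equation}\label{eq:flow}
\dot\psi=-\psi+\psi*D*\psi-\mathcal E,\qquad0\leq\mathcal E\leq\psi*D*\psi,
\end{equation}
where
\begin{equation}\label{eq:error}
\mathcal E_r(x)\leq A_r^2\sum_{w,w'}D_r(w'-w)\P_r(0,w,w',x\text{ are all connected}).
\end{equation}
By translation invariance, $\sum_x\mathcal E_r(x)$ is at most
\[
g_r:=A_r^2\|D_r\|_\infty\,\E_r\bigl[|K|^2|K\cap B_r|\bigr]\asymp r^{-d-2\alpha}\,\E_r\bigl[|K|^2|K\cap B_r|\bigr].
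\]
The four-point tree-graph inequality bounds this expectation by $\sum_{x\in B_r}(\chi^3\tau^{*2}+2\chi^2\tau^{*3})(x)$, so that
\begin{equation}\label{eq:g}
g_r\preceq r^{3\alpha-d}\,y_r^5\,\sup_z(\mu_r*\mu_r)(z+B_r).
\end{equation}

\begin{lemma}\label{lem:y}
We have $y_r\leq1+\sup_{s\geq r}g_s$ for every $r>1$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:flow} gives $\dot y\geq y^2-y-g$. Thus, beyond scale $r$, the function $f=y-1-\sup_{s\geq r}g_s$ satisfies $\dot f\geq f^2$ whenever it is positive. If it were positive at $r$, it would blow up at a finite scale.
\end{proof}

We need one deep input. Let $M_r$ be the least $n$ such that, under $\P_r$ with $\beta=\beta_c$, the probability that some cluster has at least $n$ points in $B_r$ is at most $e^{-1}$.

\begin{theorem}[The hydrodynamic condition; Hutchcroft {\cite[Section III.1.2]{III}}]\label{thm:hydro}
For the standard kernel with $d=3\alpha$ we have $M_r=o(r^{(d+\alpha)/2})=o(r^{2\alpha})$.
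\end{theorem}

\begin{lemma}\label{lem:base}
Let $\beta=\beta_c$. If $\alpha<d/3$ then $g_r\preceq r^{3\alpha-d}$. If $\alpha=d/3$ and $J$ is the standard kernel, then $g_r\to0$ and $\E_r|K\cap B_r|^2=o(r^{3\alpha})$. In both cases $y_r\to1$.
\end{lemma}

\begin{proof}
In both cases $g_r\leq h(r)(1\vee y_r)^5$ for all $\beta\in[\beta_*,\beta_c]$, with $h$ decreasing to zero. In the first case \eqref{eq:g} gives this with $h(r)=Cr^{3\alpha-d}$. In the second, the universal tightness theorem \cite[Theorem 2.2]{H21} implies that $\E_r|K\cap B_r|^2\preceq M_r\chi_r$. Cauchy--Schwarz then gives
\[
g_r\preceq r^{-5\alpha}\chi_r^{7/2}(M_r\chi_r)^{1/2}\asymp y_r^4(M_r/r^{2\alpha})^{1/2}.
\]
Choose $r_0$ with $32h(r_0)<1$. If $\beta<\beta_c$ then $y_r\to0$, and a largest $r\geq r_0$ with $y_r=2$ would contradict Lemma~\ref{lem:y}. Thus $y_r\leq2$ for $r\geq r_0$, and this persists as $\beta\uparrow\beta_c$. The claims follow, using Lemma~\ref{lem:y} and \eqref{eq:lowerchi}.
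\end{proof}

\subsection{Two continuity lemmas}

In this subsection and the next two, $J$ is the standard kernel, $d\geq3$, $\alpha_0=d/3$ and $\alpha_0\leq\alpha\leq\alpha_1:=\alpha_0+1/30$. Implicit constants depend only on $d$ and the norm. The estimates \eqref{eq:A}--\eqref{eq:g} hold with this uniformity, since $\beta_*$ and $\beta_c=\beta_c(\alpha)$ stay bounded away from $0$ and $\infty$.

\begin{lemma}\label{lem:cont}
Fix $r<\infty$. When evaluated at $\beta=\beta_c(\alpha)$, the quantities $A_r$, $\E_r|K|^j$, $\E_r[|K|^2|K\cap B_r|]$ and $\sum_x|x|^2\tau_r(x)$ are upper semicontinuous as $\alpha\downarrow\alpha_0$.
\end{lemma}

\begin{proof}
We first show that $\limsup_{\alpha\downarrow\alpha_0}\beta_c(\alpha)\leq\beta_c(\alpha_0)$. By \cite[Theorem 1.1]{H22}, any symmetric integrable kernel bounded below by $\|x\|^{-d-\alpha_1}$ satisfies $\sum_{x\in B_n}\P_{\beta_c}(0\lr x)\leq Cn^{\alpha_1}/\beta_c$, with $C$ depending only on $d$, $\alpha_1$ and the norm. Let $\beta<\limsup\beta_c(\alpha)$. Connection probabilities are lower semicontinuous in $\alpha$, so $\sum_{x\in B_n}\P_\beta(0\lr x)=O(n^{\alpha_1})=o(n^d)$ at $\alpha_0$. By uniqueness of the infinite cluster and the Harris inequality, $\beta\leq\beta_c(\alpha_0)$.

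This proves the claim for $A_r$. It also shows that, for each $\gamma>0$ and all $\alpha$ near $\alpha_0$, the function $\beta_cJ_r$ is at most $1+\gamma$ times its value at $\alpha_0$. For small $\gamma$ the dominating model is subcritical and has finite range. Now let $\gamma\downarrow0$ and use dominated convergence in the monotone coupling.
\end{proof}

\begin{lemma}\label{lem:boot}
Let $\eta>0$ and $r_0>1$. Suppose that for every $\beta\in[\beta_*,\beta_c]$,
\begin{equation}\label{eq:boot}
\sup_{r\geq r_0}y_r\leq1+\eta\quad\Longrightarrow\quad\sup_{r\geq r_0}g_r\leq\eta/2.
\end{equation}
Then both inequalities hold at $\beta_c$.
\end{lemma}

\begin{proof}
Since $y_r\preceq r^{-\alpha}\chi(\beta)$, the function $\beta\mapsto\sup_{r\geq r_0}y_r$ is continuous on $[\beta_*,\beta_c)$. It is at most $1$ at $\beta_*$, where $A_r\leq1/2$ and $\chi\leq2$. By Lemma~\ref{lem:y} it takes no value in $(1+\eta/2,1+\eta]$. It is therefore at most $1+\eta/2$ below $\beta_c$, and also at $\beta_c$ by monotone convergence.
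\end{proof}

\subsection{Crossing the line in dimensions three, four and five}

The following proposition is the main step of the paper.

\begin{prop}\label{prop:low}
Let $d\in\{3,4,5\}$. There is $\eps>0$ such that if $\alpha_0\leq\alpha<\alpha_0+\eps$ and $\beta=\beta_c$, then $y_r\leq21/20$ and $\E_r|K|^3\preceq r^{d+2\alpha}$ for all large $r$.
\end{prop}

Note that $1\leq\alpha\leq1.7$ here. Let $v_r=\sum_x|x|^2\psi_r(x)$. By \eqref{eq:flow} and symmetry, $\dot v\leq(2y-1)v+Cy^2r^2$. Since $1.1\cdot1.7<2$, integrating gives
\begin{equation}\label{eq:v}
v_r/r^2\preceq1+v_{r_0}/r_0^2\quad\text{for }r\geq r_0,\qquad\text{provided that }\sup_{r\geq r_0}y_r\leq21/20.
\end{equation}

\begin{lemma}\label{lem:initial}
At $\alpha=\alpha_0$ and $\beta=\beta_c$, there is $C_1$ such that $v_r\leq C_1r^2$ for all $r$. Moreover $\E_r|K|^j=o(r^{(2j-1)\alpha})$ for every $j\geq2$.
\end{lemma}

\begin{proof}
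The first claim follows from Lemma~\ref{lem:base} and \eqref{eq:v}. For fixed $M\geq1$, Cauchy--Schwarz gives
\[
\E_r|K|^2\leq\bigl(\E_r|K|^2\,\E_{Mr}|K\cap B_{Mr}|^2\bigr)^{1/2}+\bigl(\E_r|K|^3\,\E_r|K\setminus B_{Mr}|\bigr)^{1/2}\preceq o(r^{3\alpha})+r^{3\alpha}/M.
\]
This proves the case $j=2$. For larger $j$ use $(\E|K|^j)^2\leq\E|K|^2\,\E|K|^{2j-2}$.
\end{proof}

For $r<s$, let $\mathcal G$ be the multigraph whose vertices are the $r$-clusters and whose edges are the new edges added in passing from $\P_r$ to $\P_s$. We apply the tree-graph argument of \cite{AN} in $\mathcal G$.

\begin{lemma}\label{lem:tree}
Let $r<s<\infty$, $j\geq2$ and $\rho=1+(A_r-A_s)\chi_s$. Then
\[
\E_s|K|^j\leq\sum_T\rho^{j+1}(A_r\rho)^{n(T)-1}\prod_{i}\E_r|K|^{\deg(i)-1}.
\]
The sum is over trees with $j+1$ labelled leaves and $n(T)$ unlabelled internal vertices, all of degree at least three, and the product is over the internal vertices.
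\end{lemma}

\begin{proof}
Suppose that $x_0=0,x_1,\dots,x_j$ are connected. Take a minimal subtree of $\mathcal G$ containing their $r$-clusters, attach a leaf for each $x_i$, and suppress the vertices of degree two. This gives a tree $T$ whose internal vertices are distinct $r$-clusters.

Write $\Delta=\beta(J_s-J_r)$. A leaf edge of $T$ represents either a trivial path or an open path leaving the cluster by a new edge. It has weight at most $\one_{\{0\}}+\Delta*\tau_s$, of total mass $\rho$. An internal edge represents a path that starts and ends with a new edge. It has weight at most $\Delta+\Delta*\tau_s*\Delta$, of total mass at most $A_r\rho$. At each internal vertex, the endpoints of the incident paths are connected in the $r$-configuration. Distinct $r$-clusters are disjoint, so all these events occur disjointly. Apply BK and sum over all positions, starting from the leaves.
\end{proof}

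For a small parameter $\delta>0$ define
\[
\zeta_r=\delta\,r^{(d-3\alpha)/2}A_r^{-2}\asymp\delta\,r^{(d+\alpha)/2},\qquad m_j(r)=A_r\zeta_r^{1-j}\,\E_r|K|^j.
\]
Define absolute constants by $b_1=2$, $b_2=1$ and, for $j\geq3$, $b_j=4\sum_T\prod_ib_{\deg(i)-1}$, where $T$ runs over the trees of Lemma~\ref{lem:tree} other than the star. For $j=2$, that lemma reads $\E_s|K|^2\leq\rho^3\E_r|K|^2$. We now improve this bound.

\begin{lemma}[Cycles cause overcounting]\label{lem:cycle}
Let $L\geq4$ be an integer and let $\delta\leq1$. Let $r$ be large in terms of $L$, define $R$ by $A_R=A_r/L$, and put $\rho=1+(A_r-A_R)\chi_R$. Suppose that
\[
m_j(r)\leq b_j\ \ (1\leq j\leq8L+2),\qquad m_2(r)\geq\tfrac12,\qquad y_r\geq1-\tfrac1L,\qquad v_r\leq C_2r^2.
\]
Then
\[
\E_R|K|^2\leq\bigl(\rho^3-c_2\delta^2L^3\log L+C(L)\delta^4\bigr)\,\E_r|K|^2,
\]
where $c_2>0$ depends only on $d$, the norm and $C_2$, and $C(L)$ does not depend on $\delta$ or $r$.
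\end{lemma}

\begin{proof}
We omit the subscript $r$. Let $p(x)=1-e^{-\beta(J_R-J_r)(x)}$ be the probability of a new edge. As $r$ is large, $(1-1/L)^2A\leq\|p\|_1\leq A$. By \eqref{eq:A}, $\zeta^2\|p\|_\infty\preceq\delta^2$.

Fix $x_0=0,x_1,x_2$. Call a vertex of $\mathcal G$ a \emph{centre} if it is joined to the clusters of $x_0,x_1,x_2$ by three paths in $\mathcal G$, possibly trivial, no two of which share another vertex. If the three points are connected, there is a centre. The proof of Lemma~\ref{lem:tree} shows that the expected \emph{number} of centres, summed over $x_1$ and $x_2$, is at most $\rho^3\E|K|^2$.

A \emph{ring} is a subgraph of $\mathcal G$ consisting of a cycle of even length $n\in[4,L]$ and three disjoint legs of lengths $l_0,l_1,l_2\in[0,L]$. The legs start at three distinct vertices of the cycle, otherwise avoid it, and end at the clusters of $x_0,x_1,x_2$ respectively. Let $Y$ be the number of rings. The three starting points of the legs of a ring are all centres, and $\one(Y\geq1)\geq Y-\binom Y2$. Hence
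\begin{equation}\label{eq:over}
\E_R|K|^2\leq\rho^3\E|K|^2-\sum_{x_1,x_2}\E Y+\sum_{x_1,x_2}\E\binom Y2.
\end{equation}

\emph{A bound on diagrams.} Let $H$ be a finite connected multigraph, with loops allowed and with three marks placed on its vertices. Marks count towards degrees. Assign a point of $\Z^d$ to each half-edge and each mark, with the first mark at $0$. Let $\operatorname{val}(H)$ be the sum over assignments of
\[
\prod_{\text{edges}}p(\text{difference of the two points})\prod_{\text{vertices}}\P_r(\text{the points at the vertex are connected}).
\]
By BK, $\operatorname{val}(H)$ bounds the expected number of embeddings of $H$ in $\mathcal G$ that send the marks to the clusters of $x_0,x_1,x_2$, summed over $x_1$ and $x_2$.

Suppose that $H$ has $n_H$ vertices, has $n_H-1+q$ edges, and has all degrees in $[2,8L+3]$. Then $\sum_i(\deg(i)-2)=2q+1$. Bounding the $q$ edges outside a spanning tree by $\|p\|_\infty$ gives
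\begin{equation}\label{eq:val}
\operatorname{val}(H)\leq A^{n_H-1}\|p\|_\infty^q\prod_i\E|K|^{\deg(i)-1}\leq C(H)\frac\zeta A\bigl(\zeta^2\|p\|_\infty\bigr)^q\leq C'(H)\,\delta^{2q}\,\E|K|^2,
\end{equation}
where the last step uses $m_2\geq1/2$. The union of two distinct rings has $q\geq2$, because in a connected graph with one cycle the cycle and the paths to it are unique. The number of possible shapes of this union is bounded in terms of $L$. So the last term of \eqref{eq:over} is at most $C(L)\delta^4\E|K|^2$.

\emph{The first moment.} Let $H$ be the shape of a ring, which is specified by the lengths of its three legs and three arcs. The expected number of rings of shape $H$, summed over $x_1$ and $x_2$, is given by the sum defining $\operatorname{val}(H)$ with one change. The product over vertices is replaced by the probability that the points at each vertex are connected \emph{and} that different vertices give different clusters. By the Harris inequality, the first of these events has probability at least the original product. If the first holds and the second fails, then the clusters define a proper quotient of $H$. This quotient has $q\geq2$ and total degree at most $8L+3$. By BK and \eqref{eq:val},
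\[
\sum_{x_1,x_2}\E Y\geq\sum_H\operatorname{val}(H)-C(L)\delta^4\E|K|^2.
\]

Let $\lambda=\|p\|_1\chi\geq(1-1/L)^3$, and define symmetric probability distributions
\[
\bar p=p/\|p\|_1,\qquad\nu(x)=\E\bigl[|K|\one(x\in K)\bigr]\big/\E|K|^2.
\]
Summing first over the legs gives the identity
\[
\operatorname{val}(H)=\lambda^{l_0+l_1+l_2+n-3}\,\|p\|_1^3\,(\E|K|^2)^3\;\bigl(\bar p^{*n}*\mu^{*(n-3)}*\nu^{*3}\bigr)(0).
\]
We bound the last factor by Fourier inversion. The function $\nu$ is positive definite, since its quadratic form is a positive multiple of $f\mapsto\E\sum_{\mathcal C}|\mathcal C|\,|\sum_{x\in\mathcal C}f(x)|^2$, where $\mathcal C$ runs over the clusters. As $n$ is even, the Fourier integrand is non-negative. By \eqref{eq:A} and the bound on $v_r$,
\[
1-\hat{\bar p}(k)\preceq(r|k|)^\alpha,\qquad1-\hat\mu(k)\preceq(r|k|)^2.
\]
By Cauchy--Schwarz,
\[
1-\hat\nu(k)\leq|k|\sum_x|x|\nu(x)\leq|k|\,\frac{(\E|K|^3)^{1/2}(v_r/A)^{1/2}}{\E|K|^2}\preceq r|k|.
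\]
None of these constants depends on $L$ or $\delta$. Integrating over $|k|\leq c/(rn^{1/\alpha})$ shows that the last factor is $\succeq r^{-d}n^{-d/\alpha}$.

There are $(L+1)^3$ choices of leg lengths and $\binom{n-1}2$ choices of arc lengths, and the power of $\lambda$ is at least $(1-1/L)^{12L}\succeq1$. Also $A^3(\E|K|^2)^2r^{-d}\succeq A\zeta^2r^{-d}\succeq\delta^2$. Since $d/\alpha\leq3$,
\[
\sum_H\operatorname{val}(H)\succeq\delta^2L^3\,\E|K|^2\sum_{4\leq n\leq L,\ n\text{ even}}n^{2-d/\alpha}\succeq\delta^2L^3\log L\cdot\E|K|^2.
\]
Substituting into \eqref{eq:over} completes the proof.
\end{proof}

The factor $\log L$ is what we need. The loss from $y_r$ exceeding $1$ will also be of order $\delta^2$, but with a constant that does not depend on $L$.

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Since $g_s\preceq s^{-d-2\alpha}\E_s|K|^3\asymp\delta^2m_3(s)$, there is $C_0$ such that $m_3(s)\leq3b_3$ implies $g_s\leq C_0\delta^2$. Let $C_2$ be the bound on $v_r/r^2$ that \eqref{eq:v} gives when $v_{r_0}\leq2C_1r_0^2$, and let $c_2$ be as in Lemma~\ref{lem:cycle}. We choose the remaining parameters in the following order.
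\begin{enumerate}
\item Choose $L\geq4$ with $c_2\log L\geq8C_0+2$, and put $j_L=8L+2$.
\item Choose $\delta\leq1/2$ so small that $C(L)\delta^2\leq1$, and that $\eta:=2C_0\delta^2$ satisfies $\eta\leq1/20$ and $(1+\eta)^{2j_L}\leq5/4$.
\item Using Lemma~\ref{lem:initial}, choose $r_0$ large enough for Lemma~\ref{lem:cycle} and such that $m_j(r_0)\leq b_j/2$ for $2\leq j\leq j_L$ when $\alpha=\alpha_0$ and $\beta=\beta_c$.
\item Using Lemma~\ref{lem:cont} and monotonicity in $\beta$, choose $\eps$ so small that for all $\alpha\in[\alpha_0,\alpha_0+\eps)$ and $\beta\in[\beta_*,\beta_c]$ we have $v_{r_0}\leq2C_1r_0^2$ and $m_j(r_0)\leq b_j$ for $2\leq j\leq j_L$. We also require that
\[
\Theta:=\sup\bigl\{(s/r)^{(3\alpha-d)/2}:1\leq A_r/A_s\leq L\bigr\}
\]
satisfies $\Theta\leq1+\delta^2$ and $\Theta^{j_L}\leq5/4$. This is possible because $s/r\preceq L^{1/\alpha}$.
\end{enumerate}

We verify \eqref{eq:boot}. Assume that $y_r\leq1+\eta$ for $r\geq r_0$. Then $m_1(r)\leq b_1$ and $v_r\leq C_2r^2$ for $r\geq r_0$. Define $r_i$ by $A_{r_i}=L^{-i}A_{r_0}$. We prove by induction on $i$ that $m_j(r_i)\leq b_j$ for $2\leq j\leq j_L$.

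Write $r=r_i$ and $R=r_{i+1}$. For $r<s\leq R$ we have $\rho\leq(1+\eta)A_r/A_s$ in Lemma~\ref{lem:tree}. Each tree there has $\sum(\deg-2)=j-1$ and $n(T)\leq j-1$. The lemma therefore becomes
\begin{equation}\label{eq:recursion}
m_j(s)\leq\Theta^{j-1}(1+\eta)^{2j-1}\sum_T(A_r/A_s)^{n(T)-j+1}\prod_{i'}m_{\deg(i')-1}(r).
\end{equation}
For $3\leq j\leq j_L$, separating the star from the other trees gives
\[
m_j(s)\leq2\bigl((A_s/A_r)b_j+b_j/4\bigr).
\]
Thus $m_j(s)\leq3b_j$ on $[r,R]$, and $m_j(R)\leq b_j$. For $j=2$ there are three cases.

If $m_2(r)\leq1/2$, then \eqref{eq:recursion} gives $m_2(R)\leq1$.

Suppose next that $y_r\leq1-1/L$. By \eqref{eq:BK} we have $\chi_R\leq\rho\chi_r$, so that $\rho\leq1+(1-1/L)^2\rho$ and hence $\rho\leq2L/3$. Then $m_2(R)\leq\Theta(\rho/L)^3m_2(r)\leq1$.

In the remaining case Lemma~\ref{lem:cycle} applies. Since $(\rho/L)^3\leq(1+\eta)^3\leq1+8C_0\delta^2$, it gives
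\[
m_2(R)\leq\Theta\bigl(1+8C_0\delta^2-c_2\delta^2\log L+\delta^2\bigr)\leq(1+\delta^2)(1-\delta^2)\leq1.
\]

This completes the induction. In particular $m_3(s)\leq3b_3$, and so $g_s\leq\eta/2$, for all $s\geq r_0$. By Lemma~\ref{lem:boot} the assumption on $y$ holds at $\beta_c$, and therefore so does the bound on $m_3$.
\end{proof}

\subsection{Crossing the line in dimensions seven and above}

\begin{prop}\label{prop:high}
Let $d\geq7$. There are $\eps,\kappa>0$ such that if $\alpha_0\leq\alpha<\alpha_0+\eps$ and $\beta=\beta_c$, then $g_r=O(r^{-\kappa})$.
\end{prop}

For a measure $\nu$ on $\Z^d$, let $Q_r(\nu)$ be the largest mass it gives to a slab $\{x:z\leq x_1\leq z+r\}$. Kesten's concentration inequality \cite{Kesten} states that, for a probability measure $\nu$ and a universal constant $C$,
\begin{equation}\label{eq:Kesten}
Q_r(\nu^{*n})\leq\frac{C\,Q_r(\nu)}{\sqrt{n(1-Q_r(\nu))}}.
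\end{equation}

\begin{proof}
Let $T_r=Q_r(\psi_r)\leq y_r$. By \eqref{eq:g}, $g_r\preceq r^{3\alpha-d}y_r^4T_r$. Let $L$ be large, put $\eta=1/(2L)$, and assume that $y_r\leq1+\eta$ for $r\geq r_0$.

Given $r\geq r_0$, define $R$ by $A_R=A_r/L$, and let $\bar\Delta$ be $J_R-J_r$ normalized to have mass one. For large $L$ we have $\bar\Delta\succeq r^{-d}$ on $[-2r,2r]^d\setminus\{0\}$, so that $Q_r(\bar\Delta)\leq1-c$. Thus $\nu=\mu_r*\bar\Delta$ satisfies $Q_r(\nu)\leq\min\{Q_r(\mu_r),1-c\}$. Since $(A_r-A_R)\chi_r\leq1-1/(2L)$, it follows from \eqref{eq:BK} and \eqref{eq:Kesten} that
\[
T_R\preceq\frac Rr\,A_R\,\chi_r\sum_{n\geq0}\Bigl(1-\frac1{2L}\Bigr)^n\frac{Q_r(\mu_r)}{\sqrt{n+1}}\preceq L^{1/\alpha-1/2}\,T_r.
\]
As $\alpha\geq7/3$, we can fix $L$ so that $T_R\leq T_r/2$. Also $T_s\leq LT_R$ for $s\in[r,R]$. Iterating, we find $C,\kappa>0$, independent of $r_0$, such that $T_r\leq C(r/r_0)^{-2\kappa}$ for $r\geq r_0$. Provided that $3\alpha-d\leq\kappa$ and $r_0^{3\alpha-d}\leq2$, this gives
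\begin{equation}\label{eq:gdecay}
g_r\leq C'(r/r_0)^{-\kappa}\qquad(r\geq r_0).
\end{equation}
So there is $M$, independent of $r_0$, such that $g_r\leq\eta/2$ for $r\geq Mr_0$.

It remains to treat $r\in[r_0,Mr_0]$. By monotonicity of $\P_r$ we have $g_r\preceq g_{r'}$ whenever $r\leq r'\leq2r$. It therefore suffices to make $g$ small at finitely many scales of the form $2^ir_0$. We do this at $\alpha_0$ by taking $r_0$ large (Lemma~\ref{lem:base}). We then choose $\eps$ so that it remains true for $\alpha<\alpha_0+\eps$ and $\beta\leq\beta_c$ (Lemma~\ref{lem:cont}), and so that the two provisos above hold. This proves \eqref{eq:boot}, and Lemma~\ref{lem:boot} shows that \eqref{eq:gdecay} holds at $\beta_c$.
\end{proof}

\subsection{Pointwise estimates for $\alpha<2$}

From now on $J$ is a fixed admissible kernel, and constants may depend on it. For smooth radial kernels, the passage from \eqref{eq:exp} below to two-point estimates is also carried out in \cite{II}. Our lower bound is a variant of the long-edge argument of \cite{H24}.

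\begin{prop}\label{prop:LR}
Let $\alpha<\min\{2,d\}$ and let $\eta\in(0,1)$ satisfy $\alpha(1+3\eta)<2$. Suppose that at $\beta_c$ we have $y_r\leq1+\eta$ and $\E_r|K|^3\preceq r^{d+2\alpha}$ for all large $r$. Then the conclusions of Theorem~\ref{thm:subcritical} hold. Moreover there is $c>0$ such that
\begin{equation}\label{eq:exp}
\sum_x\tau_r(x)e^{c\|x\|/r}\preceq r^\alpha\wedge\chi(\beta)\qquad\text{for all }r\geq1\text{ and }\beta\in[\beta_c/2,\beta_c].
\end{equation}
\end{prop}

\begin{proof}
For $\theta\in\R^d$ let $z_r=\sum_x\psi_r(x)(\cosh(\theta\cdot x)-1)$, so that $z_1=0$. If $|\theta|r\leq1$, then \eqref{eq:flow} gives
\[
\dot z\leq(2y-1+z)z+C|\theta|^2r^2(y+z)^2.
\]
(By \eqref{eq:BK}, if $z$ is finite at one scale then it is finite and continuous slightly beyond it.) As long as $z\leq\eta$, we obtain
\[
z_r\preceq|\theta|^2\int_1^r(r/s)^{\alpha(1+3\eta)}s\,ds\preceq|\theta|^2r^2.
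\]
By continuity, this bound holds whenever $|\theta|r$ is at most a small constant. Hence the sum in \eqref{eq:exp} is $\preceq r^\alpha$.

Define $R_\beta>1$ by $A_{R_\beta}\chi(\beta)=1/8$, with $R_{\beta_c}=\infty$. This is possible since $A_1\geq1/2$, and $R_\beta^\alpha\asymp\chi(\beta)$. Write $F_r=\sum_x\tau_r(x)e^{\theta\cdot x}$. If $r>R_\beta$ and $|\theta|r$ is small, then $A_{R_\beta}F_{R_\beta}=y_{R_\beta}+z_{R_\beta}\leq1/4$. So \eqref{eq:BK} gives
\[
F_r\leq F_{R_\beta}\sum_{n\geq0}(2A_{R_\beta}F_{R_\beta})^n\leq4\chi(\beta).
\]
This proves \eqref{eq:exp}.

\emph{Upper bound.} For $x\neq0$, Russo's formula and \eqref{eq:exp} yield
\[
\P_\beta(0\lr x)\leq\int_1^\infty a_r(\tau_r*D_r*\tau_r)(x)\,dr\preceq\int_1^\infty\frac{(r\wedge R_\beta)^{2\alpha}}{r^{d+\alpha+1}}e^{-c\|x\|/r}dr\preceq\frac{(\|x\|\wedge R_\beta)^{2\alpha}}{\|x\|^{d+\alpha}}.
\]

\emph{Lower bound.} Let $s=\|x\|\wedge R_\beta$. For a large constant $M$, let $X_w$ be the number of points of $w+B_{Ms}$ in the $s$-cluster of $w$. By \eqref{eq:lowerchi} and \eqref{eq:exp}, $\E_sX_w\succeq s^\alpha$. Put $m=M's^{(d+\alpha)/2}$. Since $X\wedge m\geq X-X^3/m^2$, the third moment bound gives $\E_s[X_w\wedge m]\succeq s^\alpha$ when $M'$ is a large constant.

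Condition on the $s$-configuration. If $0$ and $x$ are not already connected, then by \eqref{eq:A} a new edge joins their clusters with probability at least $1-\exp(-c\|x\|^{-d-\alpha}X_0X_x)$. Since $m^2\preceq\|x\|^{d+\alpha}$, the Harris inequality gives
\[
\P_\beta(0\lr x)\succeq\|x\|^{-d-\alpha}\,\E_s\bigl[(X_0\wedge m)(X_x\wedge m)\bigr]\succeq\|x\|^{-d-\alpha}s^{2\alpha}.
\]

Finally, by the upper bound, the ball $B_{R_\beta/M}$ (when its radius is at least one) and the complement of $B_{MR_\beta}$ each contribute $O(M^{-\alpha}\chi(\beta))$ to $\chi(\beta)$. Thus $\xi(\beta)\asymp R_\beta$.
\end{proof}

\subsection{Pointwise estimates for $\alpha\geq2$}

\begin{prop}\label{prop:SR}
Let $\beta=\beta_c$. Suppose that either
\begin{itemize}
\item[\rm(i)] $2\leq\alpha<d-4$ and $g_r=O(r^{-\kappa})$ for some $\kappa>0$; or
\item[\rm(ii)] $d=6$, $\alpha=2$ and $g_r\to0$.
\end{itemize}
Then $\P_{\beta_c}(0\lr x)\asymp G(x)$.
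\end{prop}

We assume these hypotheses throughout the subsection, so that $y_r\geq1$ and $y_r\to1$. Put $\sigma_r=\log(1+r)$ if $\alpha=2$, and $\sigma_r=1$ if $\alpha>2$. The natural length scale of $\P_r$ is now
\[
\ell_r=(\sigma_r/A_r)^{1/2},\qquad\text{which satisfies }\ell_r/r\to\infty.
\]
For smooth radial kernels with $d>3\alpha$, the moment bounds in the next lemma are contained in \cite{I}.

\begin{lemma}\label{lem:spread}
For each $j\geq1$ we have $\sum_x|x|^{2j}\mu_r(x)\preceq\ell_r^{2j}$. There are $c,\kappa'>0$ such that, for all large $r$ and all $k\in[-\pi,\pi]^d$,
\[
0\leq\hat\mu_r(k)\leq\exp\bigl(-c\min\{1,\ell_r^2|k|^2\}\bigr)\qquad\text{and}\qquad y_r-1\preceq(\ell_r/r)^{-\kappa'}.
\]
\end{lemma}

\begin{proof}
Regard the following as functions of $t$:
\[
u_k=y-\hat\psi(k)=\sum_x(1-\cos k\cdot x)\psi(x),\qquad v_k=\sum_x(k\cdot x)^2\psi(x)\geq2u_k.
\]

\emph{Step 1: a crude lower bound.} By \eqref{eq:flow} and $y\geq1$,
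\[
\dot u_k\geq u_k(1-u_k)+(1-\hat D(k))(y-u_k)^2-2g.
\]
While $u_k\leq1/2$, the ratio $q=u_k/(1-u_k)$ therefore satisfies $\dot q\geq q+(1-\hat D(k))-8g$. For large $r$ we have $1-\hat D_r(k)\succeq\min\{1,r^2|k|^2\}$ on $[-\pi,\pi]^d$. Fix a large $t_0$, and let $t(k)$ be the first time from $t_0$ onwards at which $u_k\geq1/2$. Then $u_k\geq1/2$ at all later times. Since $\dot q\succeq1$ once $r\geq1/|k|$, we also have $t(k)\leq\alpha\log(1/|k|)+C$.

Next let $n=2^{10}$. Since $1-\cos n\theta\leq n^2(1-\cos\theta)$, we have $u_k\geq1/(2n^2)$ at time $t(nk)$. We may assume that $8g\leq1/(4n^2)$ after $t_0$. Then $q-1/(4n^2)$ grows at exponential rate at least one until time $t(k)$, and so $t(k)\leq t(nk)+\log(4n^2)$. Iterating gives $t(k)\leq2.2\log(1/|k|)+C$.

Now $v_k$ is quadratic in $k$ and is at least $1$ after time $t(k)$. The two bounds on $t(k)$ thus show that, after increasing $t_0$,
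\begin{equation}\label{eq:crude}
v_k\succeq|k|^2\max\{r^2,e^{0.9t}\}\qquad(t\geq t_0,\ k\in\R^d).
\end{equation}
In the other direction, \eqref{eq:flow} gives
\begin{equation}\label{eq:vup}
\dot v_k\leq(2y-1)v_k+Cr^2|k|^2.
\end{equation}
Since $r^2\asymp e^{2t/\alpha}$ and $\alpha\geq2$, these two inequalities imply
\begin{equation}\label{eq:growth}
v_k(t)\preceq e^{1.1(t-t')}v_k(t')\qquad(t\geq t'\geq t_0).
\end{equation}

\emph{Step 2: higher moments.} Let $|k|=1$, and put
\[
V(t)=\sup_{t_0\leq t'\leq t}e^{3(t-t')/4}v_k(t'),\qquad U_j=\sum_x(k\cdot x)^{2j}\psi(x).
\]
We claim that $U_j\preceq V^j$ for each $j$, uniformly in $k$. This is trivial for $j=1$. For $j\geq2$, expand the moment of $\psi*D*\psi$ in \eqref{eq:flow}. Odd moments vanish and $r^2\preceq V$, so by induction $\dot U_j\leq(2y-1)U_j+CV^j$. The claim follows, since $2y-1\to1$ while $V^j$ grows at exponential rate at least $3/2$.

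By H\"older's inequality and $\mathcal E\leq\psi*D*\psi$, we have
\[
\sum_x(k\cdot x)^2\mathcal E(x)\leq g^{3/4}\Bigl(\sum_x(k\cdot x)^8\mathcal E(x)\Bigr)^{1/4}\preceq g^{3/4}V.
\]
Hence $\dot v_k\geq v_k+cr^2-Cg^{3/4}V$. At late times, $e^{-3t/4}v_k$ is therefore increasing whenever it is at least half of its running maximum. By \eqref{eq:crude} it tends to infinity uniformly in $k$. So it equals its running maximum at some late time, bounded uniformly in $k$, and increases from then on. Thus $V=v_k$ after a time $t_1$ that does not depend on $k$. For $t\geq t_1$ and $|k|=1$, we conclude that
\begin{equation}\label{eq:vlow}
U_j\preceq v_k^j\qquad\text{and}\qquad\frac d{dt}(Av_k)\geq cAr^2-Cg^{3/4}Av_k.
\end{equation}

\emph{Step 3: the Fourier transform.} By the case $j=2$ of \eqref{eq:vlow} and Taylor's theorem, there is $c_0\in(0,1)$ such that $u_k\geq v_k/4$ whenever $t\geq t_1$ and $v_k\leq c_0$. For small $k\neq0$, let $t_k$ be the time at which $v_k=c_0$. This time is as late as we wish if $k$ is small enough. For all other non-zero $k\in[-\pi,\pi]^d$, let $t_k$ be a fixed late time by which $u_k\geq1/2$, as provided by Step 1. In both cases $v_k\preceq1$ and $\hat\psi(k)\leq1-c_0/8$ at time $t_k$.

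By \eqref{eq:flow}, $\varphi=\hat\psi(k)$ satisfies $\dot\varphi\leq-\varphi(1-\varphi)+g$. So after $t_k$ it stays below $1-c_0/8$, falls below $1/20$ in bounded time, and then satisfies $\dot\varphi\leq-0.95\varphi+g$. Let $\tilde g(t)=\sup_{t_0\leq t'\leq t}e^{-0.9(t-t')}g(t')$. Using \eqref{eq:growth}, we obtain for all large $t$ that
\begin{equation}\label{eq:fourier}
1-\hat\mu(k)\succeq\min\{1,v_k\}\qquad\text{and}\qquad\hat\mu(k)\preceq v_k^{-3/4}+\tilde g.
\end{equation}

\emph{Step 4: decay of $g$ in case (ii).} Here $Ar^2\asymp1$. Let $\omega=\min_{|k|=1}Av_k$, so that $v_k\succeq\omega r^2|k|^2$. Esseen's inequality \cite{Esseen} states that $\sup_z\nu(z+B_r)\preceq r^d\int_{|k|\leq1/r}|\hat\nu(k)|\,dk$ for any probability measure $\nu$. Combining it with \eqref{eq:g} and \eqref{eq:fourier} gives
\[
g\preceq\omega^{-3/2}+\tilde g^2.
\]
Insert this into the definition of $\tilde g$. We have $\omega(t)\preceq e^{0.1(t-t')}\omega(t')$ by \eqref{eq:growth}, and $e^{-0.9(t-t')}\tilde g(t')\leq\tilde g(t)$. Thus, for any large $t_2$ and all $t\geq t_2$,
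\[
\tilde g(t)\leq C(t_2)\,\omega(t)^{-3/2}+C\,\tilde g(t)\sup_{t'\geq t_2}\tilde g(t').
\]
Since $\tilde g\to0$, the last term can be absorbed, and $g\preceq\omega^{-3/2}$.

Taking the minimum over $k$ in \eqref{eq:vlow} gives $\dot\omega\geq c-Cg^{3/4}\omega$. As $g\to0$, this shows first that $\omega\to\infty$. It then shows that $\dot\omega\geq c-C\omega^{-1/8}\geq c/2$ eventually. Hence $\omega\succeq t$ and $g\preceq t^{-3/2}$ for large $t$.

\emph{Step 5: conclusion.} In both cases, Lemma~\ref{lem:y} now gives the claimed bound on $y-1$, and both $g^{3/4}$ and $y-1$ are integrable in $t$. Integrating \eqref{eq:vup} and \eqref{eq:vlow} shows that, for $|k|=1$ and large $t$,
\[
Av_k\asymp1+\int_{t_1}^tAr^2\,dt'\asymp\sigma_r.
\]
Thus $v_k\asymp\ell_r^2|k|^2$ for all $k$. The remaining claims follow from \eqref{eq:vlow} and \eqref{eq:fourier}.
\end{proof}

\begin{lemma}\label{lem:walk}
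For each $h\in(0,1)$ and all $r$ large in terms of $h$,
\begin{equation}\label{eq:walkup}
\sup_{\|w\|\geq h\ell_r}\tau_r(w)\preceq\sigma_r^{-1}(h\ell_r)^{2-d}\qquad\text{and}\qquad\mu_r(B_{h\ell_r})\preceq h,
\end{equation}
with constants independent of $h$. Moreover there is $h_0>0$ such that, for large $r$,
\begin{equation}\label{eq:walklow}
(\mu_r*\mu_r)(z)\succeq\ell_r^{-d}\qquad\text{whenever }\|z\|\leq2h_0\ell_r.
\end{equation}
\end{lemma}

\begin{proof}
Let $N=(\ell_r/r)^\gamma$ with $\gamma=\min\{1/2,\kappa'/4\}$, and define $s$ by $A_s=NA_r$. For large $r$ we have $s\geq\sqrt r$, and so
\[
\ell_s^2\asymp\ell_r^2/N,\qquad r\preceq\ell_s,\qquad\ell_s/s\leq N^{O(1)},\qquad y_s=1+O(N^{-2}).
\]
Let $\bar\Delta$ be $J_r-J_s$ normalized to have mass one. It is supported on $B_r$, and $\|\bar\Delta\|_\infty\preceq s^{-d}$. By \eqref{eq:BK},
\[
\tau_r\leq S:=\chi_s\sum_{n\geq0}\lambda^nP_n,\qquad P_n=\mu_s^{*(n+1)}*\bar\Delta^{*n},\qquad\lambda=1-\frac1N+O(N^{-2}).
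\]
We have $\chi_s/\chi_r=(1+o(1))/N$. Hence $\|S\|_1=(1+o(1))\chi_r$, and therefore $\|S-\tau_r\|_1=o(\chi_r)$.

Let $Z$ be a sum of independent variables with laws $\mu_s$ and $\bar\Delta$, and let $p$ be a large fixed integer. If there are at most $n+1$ summands of each type, then Lemma~\ref{lem:spread} and symmetry give $\E|Z|^{2p}\preceq((n+1)\ell_s^2)^p$. Thus
\begin{equation}\label{eq:tail}
\P(\|Z\|\geq h\ell_r/2)\preceq\min\Bigl\{1,\frac{n+1}{h^2N}\Bigr\}^p.
\end{equation}
Suppose instead that $n\geq\sqrt N$, with at least $n/2$ summands of the first type and at least two of the second. Then Fourier inversion, Lemma~\ref{lem:spread} and Parseval's identity for $\bar\Delta$ give
\begin{equation}\label{eq:sup}
\sup_w\P(Z=w)\preceq(n\ell_s^2)^{-d/2}+e^{-cn}s^{-d}\preceq(n\ell_s^2)^{-d/2}.
\end{equation}

\emph{Upper bounds.} Let $\|w\|\geq h\ell_r$. For $n\geq\sqrt N$, split the sum defining $P_n$ into two halves, one of which must have norm at least $\|w\|/2$. By \eqref{eq:tail} and \eqref{eq:sup},
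\[
\sum_{n\geq\sqrt N}P_n(w)\preceq\sum_{n\geq1}(n\ell_s^2)^{-d/2}\min\Bigl\{1,\frac n{h^2N}\Bigr\}^p\preceq\ell_s^{-d}(h^2N)^{1-d/2}.
\]
For $1\leq n<\sqrt N$, bound one factor $\bar\Delta$ by $Cs^{-d}\one_{B_r}$ and apply \eqref{eq:tail} to the others. This gives $P_n(w)\preceq s^{-d}(h^2\sqrt N)^{-p}$. The same bound holds for $n=0$, since the same argument applied to Russo's formula gives
\[
\tau_s(w)\preceq\int_1^su^{\alpha-d-1}(\ell_u/\|w\|)^{2p}du\preceq s^{\alpha-d}(\ell_s/\|w\|)^{2p}.
\]
As $\ell_s/s\leq N^{O(1)}$, the terms with $n<\sqrt N$ are negligible when $p$ is large. Multiplying by $\chi_s\asymp\ell_s^2/\sigma_r$ proves the first bound in \eqref{eq:walkup}.

For the second bound, the terms with $n<hN$ contribute $O(h)$ to $S(B_{h\ell_r})/\chi_r$. By \eqref{eq:sup}, the other terms contribute $O((h\ell_r)^d(h\ell_r^2)^{-d/2})=O(h^{d/2})$.

\emph{Lower bound.} Choose $M$ so that $B=B_{M\ell_r}$ satisfies $\mu_r(B)\geq3/4$. Choose $b>0$ so small that $f=(\chi_s/\chi_r)\sum_{n\geq bN}\lambda^nP_n$ satisfies $\|\mu_r-f\|_1\leq1/8$ for large $r$. By Parseval's identity and Lemma~\ref{lem:spread},
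\[
\|f(\cdot+z)-f\|_2^2\preceq|z|^2\ell_r^{-d-2}+e^{-cbN}s^{-d}.
\]
By Cauchy--Schwarz, if $h_0$ is small and $\|z\|\leq2h_0\ell_r$, then $\sum_{w\in B}|f(w+z)-f(w)|\leq1/4$. It follows that
\[
\sum_{w\in B}\min\{\mu_r(w),\mu_r(w+z)\}\geq1/4.
\]
Cauchy--Schwarz and symmetry now give $(\mu_r*\mu_r)(z)=\sum_w\mu_r(w)\mu_r(w+z)\geq1/(16|B|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:SR}]
\emph{Upper bound.} For $R<\infty$, the function $\tau_R$ decays exponentially, so $H_R=\sup_x\tau_R(x)/G(x)$ is finite. Fix a small $h$, let $x$ be large in terms of $h$, and define $r$ by $h\ell_r=\|x\|$. The implicit constants in this part of the proof do not depend on $h$.

By \eqref{eq:walkup}, $\tau_r(w)\preceq G(x)$ whenever $\|w\|\geq\|x\|/2$. We also have $\beta(J-J_r)*G\preceq A_rG$. Indeed, when this convolution is evaluated at $z$, the arguments of $G$ outside $B_{\|z\|/2}$ contribute $O(A_rG(z))$, and by \eqref{eq:A} the others contribute $O((r\vee\|z\|)^{-d-\alpha}\langle z\rangle^dG(z))$. Thus \eqref{eq:BK}, or monotonicity if $R\leq r$, gives
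\[
\tau_R(x)\preceq G(x)+H_R\sum_w\psi_r(w)G(x-w).
\]
We split the sum into three parts.
\begin{itemize}
\item The terms with $\|w\|<\|x\|/2$ contribute $O(hG(x))$, by \eqref{eq:walkup}.
\item The terms with $\|x-w\|>\|x\|/\sqrt h$ contribute $O(hG(x))$, since $G(x-w)\leq hG(x)$ there.
\item The remaining terms contribute at most a constant times
\[
A_rG(x)\sum_{\|z\|\leq\|x\|/\sqrt h}G(z)\preceq G(x)\frac{A_r\|x\|^2}{h\sigma_r}=hG(x).
\]
\end{itemize}
Fixing $h$ small, we obtain $H_R\leq C+H_R/2$ with $C$ independent of $R$. Letting $R\to\infty$ proves the upper bound.

\emph{Lower bound.} Let $x$ be large, define $r_x$ by $h_0\ell_{r_x}=\|x\|$, and let $r\in[r_x,2r_x]$. Since $r=o(\ell_r)$, \eqref{eq:walklow} gives
\begin{equation}\label{eq:main}
(\tau_r*D_r*\tau_r)(x)\succeq\chi_r^2\ell_r^{-d}\asymp\sigma_r^{-2}\|x\|^{4-d}.
\end{equation}
Write $\Gamma=\tau_r*D_r*\tau_r$ and $\Pi(w)=\tau_r(w)\Gamma(w)$. Applying the tree-graph inequality in \eqref{eq:error} yields
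\[
A_r^{-2}\mathcal E_r(x)\leq2(\Pi*\tau_r*\tau_r)(x)+\chi_r\Gamma(0)\,(\tau_r*\tau_r)(x).
\]
The upper bound just proved implies that
\[
(\tau_r*\tau_r)(w)\preceq\sigma_{\langle w\rangle}^{-2}\langle w\rangle^{4-d}\qquad\text{and}\qquad\Gamma(w)\preceq\sigma_{r\vee\|w\|}^{-2}(r\vee\|w\|)^{4-d}.
\]
Consequently $\chi_r\Gamma(0)\preceq\sigma_r^{-2}r^{\alpha+4-d}$, while both $\|\Pi\|_1$ and $\sup_{\|w\|\geq r}\|w\|^d\Pi(w)$ are $O(\sigma_r^{-2}r^{6-d})$. All three quantities tend to zero under either (i) or (ii). Splitting the convolution with $\Pi$ according to whether its argument is within $\|x\|/2$ of $x$, we find that $A_r^{-2}\mathcal E_r(x)=o(\sigma_r^{-2}\|x\|^{4-d})$. This is negligible compared with \eqref{eq:main}. Therefore
\[
\P_{\beta_c}(0\lr x)\geq\int_{r_x}^{2r_x}a_r\bigl(\Gamma(x)-A_r^{-2}\mathcal E_r(x)\bigr)dr\succeq A_{r_x}\sigma_{r_x}^{-2}\|x\|^{4-d}\asymp G(x).\qedhere
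\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:critical} and~\ref{thm:subcritical}]
Under (A), Lemma~\ref{lem:base} gives $g_r\preceq r^{3\alpha-d}$ and $y_r\to1$ at $\beta_c$. In particular $\E_r|K|^3\preceq r^{5\alpha}\leq r^{d+2\alpha}$. If $\alpha<2$, apply Proposition~\ref{prop:LR}. If $\alpha\geq2$, then $d\geq7$ and $\alpha<d-4$, so Proposition~\ref{prop:SR}(i) applies.

Under (B), take $\eps\leq1/30$. For $d\in\{3,4,5\}$, combine Proposition~\ref{prop:low} with Proposition~\ref{prop:LR}, taking $\eta=1/20$. For $d=6$, combine Lemma~\ref{lem:base} with Proposition~\ref{prop:SR}(ii). For $d\geq7$, combine Proposition~\ref{prop:high} with Proposition~\ref{prop:SR}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
By Theorem~\ref{thm:critical}, $\nabla_{\beta_c}\preceq\sum_xG(x)(G*G)(x)$. The summand is $O(\langle x\rangle^{3\alpha-2d})$ if $\alpha<2$, and $O(\langle x\rangle^{6-2d}\sigma_{\langle x\rangle}^{-3})$ if $\alpha\geq2$. The sum converges in all three cases. The mean-field estimates are the standard consequences of the triangle condition \cite{AN,BA,Htri}.
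\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
In our notation, condition (CL) of \cite{II} states that $\beta_c<\infty$ and that, at $\beta_c$, $\sum_x|x|^p\mu_r(x)\leq C_pr^p$ for all $p>0$ and $r\geq1$. This follows from \eqref{eq:exp} and \eqref{eq:lowerchi}. Since $d<3\alpha$, the theorem of \cite{II} quoted before the corollary applies.
\end{proof}

\end{document}
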